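\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tO}{\tilde{O}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\cp}{\mathrm{cap}}
\newcommand{\slk}{\mathrm{sl}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\inner}[1]{\langle#1\rangle}

\title{Accelerated Parallel Transshipment and Maximum Flow\\ in Near-Linear Work}
\author{Claude}
\date{Autonomous unpublished manuscript}

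\begin{document}
\maketitle

\begin{abstract}
We give randomized parallel algorithms for $(1+\eps)$-transshipment and $(1+\eps)$-maximum flow in undirected graphs with $\tO(1/\eps)$ depth and $\tO(m)$ work, for all $\eps\ge 1/\mathrm{poly}(n)$. Both return feasible primal and dual solutions. At this depth, Grunau, Kyng and Zuzic needed $\tO(m/\eps)$ work. Our work bound is optimal up to logarithmic factors and matches the recent sequential algorithm of Wice.

There are two main ingredients. The first is a deterministic solver for sparse linear inequalities whose depth is governed by the $\ell_\infty$ norm of a solution and whose work is governed by its $\ell_1$ norm. The second, needed for transshipment, is a sparse linear description of potential differences that controls both norms at once. We build it from neighborhood covers and a congestion approximator.
\end{abstract}

\tableofcontents

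\section{Introduction}

Maximum flow and shortest paths are standard tests of how much parallelism a graph algorithm can have without doing more work than a sequential one. We study their $(1+\eps)$-approximate versions on undirected graphs with $n$ nodes and $m$ edges. In place of shortest paths we treat the more general transshipment problem.

Grunau, Kyng and Zuzic~\cite{GKZ25} solve both problems with $\tO(\eps^{-1})$ depth and $\tO(\eps^{-1}m)$ work.\footnote{$\tO$ suppresses factors polylogarithmic in $n$.} Since then, Wice~\cite{Wic26} has shown that exact minimum-cost flow takes only $\tO(m)$ sequential time. His algorithm performs $\tO(m)$ coordinate steps one after another. The parallel algorithms therefore do a factor $\eps^{-1}$ more work than the best sequential one. We remove this factor and keep the depth.

\begin{theorem}\label{thm:flow}
For $n^{-O(1)}\le\eps\le1$, a randomized PRAM algorithm computes, with high probability, feasible $(1+\eps)$-approximate primal and dual solutions to undirected maximum flow with $\tO(\eps^{-1})$ depth and $\tO(m)$ work.
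\end{theorem}

Our main theorem gives the same bounds for transshipment.

\begin{theorem}\label{thm:ts}
For $n^{-O(1)}\le\eps\le1$, a randomized PRAM algorithm computes, with high probability, feasible $(1+\eps)$-approximate primal and dual solutions to undirected transshipment with $\tO(\eps^{-1})$ depth and $\tO(m)$ work.
\end{theorem}

The algorithms of~\cite{GKZ25} run $\tO(\eps^{-1})$ iterations of a first-order method, and each iteration touches every edge. We also run $\tO(\eps^{-1})$ iterations, but an average variable takes part in only $\tO(1)$ of them.

We do not improve the distributed bounds of~\cite{GKZ25}. Their transshipment algorithm is also deterministic, whereas ours uses the randomized congestion approximator of~\cite{AKL24}.

\textbf{Transshipment and shortest path.} Let $G=(V,E,w)$ be a graph with arbitrarily oriented edges. Let $W=\mathrm{diag}(w)$, and let $B$ be the incidence matrix, whose column for $e=(u,v)$ is $1_u-1_v$. A demand is a vector $d\in\R^V$ with sum zero. Transshipment is the pair of programs
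\[
\textbf{Primal: }\min_{f}\ \norm{Wf}_1: Bf=d,\qquad
\textbf{Dual: }\max_{\phi}\ \inner{d,\phi}:\norm{W^{-1}B^\top\phi}_\infty\le1 .
\]
For $d=1_s-1_t$ the optimum is the $s$--$t$ distance. This case shows what a smaller depth would entail. Take a layered directed graph with $s$ in layer $0$ and $t$ in layer $h$. Then $s$ reaches $t$ exactly when their undirected distance is $h$. So depth $\tO(\eps^{-1+c})$ in Theorem~\ref{thm:ts}, for a constant $c>0$, would beat breadth-first search on $h$-layer graphs with near-linear work for every $h$. As far as we know this is open. We prove no lower bound on the depth.

\textbf{Maximum flow.} Here edge $e$ has capacity $1/w_e$, and the goal is to route $d$ with minimum congestion:
\[
\textbf{Primal: }\min_{f}\ \norm{Wf}_\infty: Bf=d,\qquad
\textbf{Dual: }\max_{\phi}\ \inner{d,\phi}:\norm{W^{-1}B^\top\phi}_1\le1 .
\]

\textbf{Related work.} Preconditioned first-order methods for undirected maximum flow were introduced in~\cite{She13,KLOS14} and made near-linear by Peng~\cite{Pen16}. Sherman extended them to transshipment~\cite{She17a} and obtained the $\eps^{-1}$ rate for maximum flow through area convexity~\cite{She17b}. That method developed into the box-simplex framework~\cite{JT23}. Sidford and Tian~\cite{ST18} used coordinate methods to solve maximum flow in $\tO(m+\sqrt{mn}/\eps)$ sequential time. Exact minimum-cost flow was solved in $m^{1+o(1)}$ time by Chen et al.~\cite{CKL22} and in $\tO(m)$ time by Wice~\cite{Wic26}.

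In the parallel setting, near-linear work and polylogarithmic depth for constant $\eps$ are due to~\cite{Li20,ASZ20,RGH22} for transshipment and to~\cite{AKL24} for maximum flow. Haeupler et al.~\cite{HJL25} handle more general flow problems with $n^{o(1)}$ overhead. In all of these, and in~\cite{GKZ25}, the work grows polynomially with $\eps^{-1}$. The exact algorithm of~\cite{BGJV25} has $\tO(\sqrt n)$ depth and $\tO(m+n^{1.5})$ work.

\section{Technical Overview}

Both problems ask for a point of minimum $\ell_\infty$ norm in an affine subspace of $\R^E$. Suppose we hold a well-centered feasible point, and measure the change on each edge in units of its current slack. The step to the optimum then has $\ell_1$ norm $\tO(m)$. If all slacks are $\Omega(\eps)$, it also has $\ell_\infty$ norm $O(1/\eps)$. Wice~\cite{Wic26} showed that accelerated coordinate descent turns an $\ell_1$ bound of this kind into near-linear time, and we follow him in this. Our solver also turns the $\ell_\infty$ bound into a bound on the depth. For a matrix $A$ and a vector $z$, define
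\[
\load_A(z):=\sum_{(j,i):\,A_{ji}\ne0}|z_i| .
\]

\begin{theorem}\label{thm:solver}
Let $A$ have at most $N\ge 2$ rows, columns and non-zero entries, and rows of $\ell_1$ norm at most $1$. Let $b$ be a vector, $R\ge1$ and $\eta\in(0,1]$. A deterministic algorithm with $\frac N\eta\log^{O(1)}\frac N\eta$ work and $\frac R\eta\log^{O(1)}\frac N\eta$ depth returns one of the following.
\begin{itemize}
\item A \emph{solution}: a vector $x$ with $Ax\le b+\eta\mathbf 1$.
\item A \emph{certificate}: a vector $Y\ge0$ such that $\inner{Y,Az-b}>0$ for all $z$ with $\norm z_\infty\le R$ and $\load_A(z)\le N$.
\end{itemize}
\end{theorem}

We prove this in Section~\ref{sec:solver}. To apply it, we must describe the relevant subspace by sparse equations that respect both norms. The next definition takes the place of the linear cost approximators of~\cite{GKZ25}. Call a procedure \emph{cheap} if it has $\tO(m)$ work and $\tO(1)$ depth.

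\begin{definition}[Tester]
An $\alpha$-tester for a subspace $\cL\subseteq\R^E$ is a matrix $K$ that acts on pairs $(q,a)$, where $q\in\R^E$ and $a$ is a vector of auxiliary variables. It has at most $\alpha m$ non-zero entries, its rows have $\ell_1$ norm at most $1$, and the following hold.
\begin{itemize}
\item[(T1)] For every $q\in\cL$ there exists $a$ with $K(q,a)=0$, $\norm a_\infty\le\alpha\norm q_\infty$ and $\load_K(q,a)\le\alpha\norm q_1$.
\item[(T2)] Given $(q,a)$, a cheap procedure finds $q'\in\cL$ with $\norm{q'-q}_\infty\le\alpha\norm{K(q,a)}_\infty$.
\item[(T3)] Given $g\in\R^E$, a cheap procedure finds $g'\in g+\cL^\perp$ with $\norm{g'}_1\le2\mu(g)+\norm g_1/12$, where
\[
\mu(g):=\min_{h\in g+\cL^\perp}\norm h_1=\max\{\inner{g,q}:q\in\cL,\ \norm q_\infty\le1\}.
\]
\end{itemize}
\end{definition}

Section~\ref{sec:reg} shows that testers suffice for $\ell_\infty$ regression. For maximum flow, a congestion approximator is already a tester (Section~\ref{sec:flow}). Transshipment needs a new construction (Section~\ref{sec:ts}).

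\textbf{Notation and assumptions.} Graphs are connected, weights are integers in $[1,n^{O(1)}]$, and $d\ne0$. We assume that $\eps\ge n^{-O(1)}$ is below a small constant, and we prove accuracy $1+O(\eps)$. As is usual for box-simplex methods, we count arithmetic operations on reals, including $\exp$ and $\log$, at unit cost. We write $\circ$ for the entrywise product. Randomized subroutines are called $\tO(1)$ times in total, and we condition on their success.

\subsection{Preliminaries: Parallel Subroutines}

\begin{fact}[\cite{AKL24,RGH22}; see Theorems 1.1 and 1.2 of~\cite{GKZ25}]\label{fact:two}
For either problem and any demand, a cheap procedure finds feasible primal and dual solutions whose values are within a factor $2$ of each other. For maximum flow it is randomized and succeeds with high probability.
\end{fact}

Let $\cT$ be a rooted tree with leaf set $V$. For a non-root node $\nu$, let $\nu^+$ be its parent and $S_\nu\subsetneq V$ the set of leaves below it. Let $\cp(\nu)$ be the sum of $1/w_e$ over the edges of $G$ with exactly one endpoint in $S_\nu$.

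\begin{fact}[Congestion approximator~\cite{AKL24}]\label{fact:tree}
A cheap randomized procedure finds such a tree of height $O(\log n)$ that has the following property with high probability, for some $\alpha_0=\tO(1)$. Every demand $d'$ is routed by some flow $f$ with $\norm{Wf}_\infty\le\alpha_0\max_\nu|d'(S_\nu)|/\cp(\nu)$.
\end{fact}

\begin{fact}[Box-simplex game~\cite{JT23}]\label{fact:box}
Let $K$ have $\tO(m)$ non-zero entries and rows of $\ell_1$ norm at most $1$. Given $g$ and $\gamma\ge\zeta>0$, in $\tO(\gamma/\zeta)$ cheap iterations one finds $\lambda$ with
\[
\norm{g-K^\top\lambda}_1\le\max_{\norm q_\infty\le1}\big(\inner{g,q}-\gamma\norm{Kq}_\infty\big)+\zeta .
\]
\end{fact}

\subsection{Solving \texorpdfstring{$\ell_\infty$}{l-infinity} Regression with Testers}\label{sec:reg}

For a subspace $\cL\subseteq\R^E$ and a positive vector $s$, let $\cL_s:=\{q:s\circ q\in\cL\}$.

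\begin{proposition}\label{prop:reg}
Let $\cX=x^0+\cL$, where $0<\norm{x^0}_\infty\le2\min_{x\in\cX}\norm x_\infty$. Suppose that a cheap procedure builds an $\tO(1)$-tester for $\cL_s$ whenever the entries of $s$ are powers of two in $[\Omega(\eps),2]$. Then with $\tO(m)$ work and $\tO(1/\eps)$ depth we can find $x\in\cX$ and a non-zero $y\in\cL^\perp$ with
\[
\inner{y,x}\ge(1-O(\eps))\norm y_1\norm x_\infty .
\]
\end{proposition}

Scale so that $\norm{x^0}_\infty=1$. Then $t^*:=\min_{x\in\cX}\norm x_\infty$ lies in $[\frac12,1]$. For a \emph{level} $t\le2$, let $P_t:=\{x\in\cX:\norm x_\infty\le t\}$. This polytope has $2m$ constraints $c=(e,\pm)$, with slacks $\slk^t_c(x):=t\mp x_e$.

\begin{definition}
A point $x\in P_t$ is \emph{$(\Lambda,\delta)$-central at level $t$} if all its slacks are at least $\delta$ and $\sum_c\slk^t_c(x')/\slk^t_c(x)\le\Lambda m$ for every $x'\in P_t$.
\end{definition}

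Given such a point, let $s_e$ be the smaller of the two slacks at $e$, rounded down to a power of two. Put
\[
u_c(q):=\frac{\slk^t_c(x+s\circ q)}{\slk^t_c(x)}=1\mp\frac{s_e}{\slk^t_c(x)}\,q_e,
\qquad Q:=\{q\in\cL_s:u(q)\ge0\}.
\]
So $Q$ is $P_t$ in the coordinates $q$, and it contains $\cL_s\cap[-1,1]^E$. For $q\in Q$, the constraint $c$ with the smaller slack at $e$ gives $|q_e|\le2(1+u_c(q))$. Also $|s_eq_e|\le4$. Hence
\begin{equation}\label{eq:norms}
\norm q_1\le2(1+\Lambda)m\quad\text{and}\quad\norm q_\infty\le8/\delta\qquad\text{for all }q\in Q.
\end{equation}
Finally, if $q\in\cL_s$ and $u(q)\ge-\eta\mathbf 1$, then $q/(1+\eta)\in Q$.

\begin{lemma}[Oracle]\label{lem:oracle}
Let $x$ be $(\tO(1),\Omega(\eps))$-central and let $1/\eta=\tO(1)$. Consider a system $A(q,v)\le b$ in variables $q_e$ and, optionally, $v_{e,\pm}$. Suppose that its rows have $\ell_1$ norm $O(1)$ and its columns have $O(1)$ non-zero entries. With $\tO(m)$ work and $\tO(1/\eps)$ depth we can find either
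\begin{itemize}
\item a solution $(q,v)$ with $q\in\cL_s$ and $A(q,v)\le b+\eta\mathbf 1$, or
\item a certificate $Y\ge0$ with $\inner{Y,A(q,v)-b}>0$ whenever $q\in6Q$ and $|v_{e,\pm}|\le1+|q_e|$ for all $e$.
\end{itemize}
\end{lemma}
\begin{proof}
Build an $\alpha$-tester $K$ for $\cL_s$, and append the rows $\pm K(q,a)\le0$. By~\eqref{eq:norms} and (T1), each pair $(q,v)$ of the second item extends to a vector $(q,v,a)$ with $K(q,a)=0$, $\ell_\infty$ norm $\tO(1/\eps)$ and load $\tO(m)$. Scale the rows by a constant, and apply Theorem~\ref{thm:solver} with these bounds and accuracy $\eta/O(\alpha)$. If it returns a solution, move $q$ into $\cL_s$ by (T2). If it returns a certificate, discard the appended rows, which vanish on all the extensions.
\end{proof}

The oracle is too coarse to locate the analytic center, since it cannot see a few very badly centered slacks through the logarithmic barrier. We restore centrality by a greedy procedure with doubling caps. Let $J:=\lceil\log_2(32/\eps)\rceil$ and $\Lambda_0:=300J^2$.

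\begin{lemma}[Recentering]\label{lem:center}
Given an $(8\Lambda_0,\delta)$-central point with $\delta\ge\eps/8$, we can find a $(\Lambda_0,\delta/2)$-central point at the same level with $\tO(1)$ oracle calls.
\end{lemma}
\begin{proof}
Let $U_0$ be the set of all constraints. Given $U_j$, define
\[
F_j(q):=\sum_{c\in U_j}\min\{u_c(q),2^j\},\qquad F_j^*:=\max_{q\in Q}F_j(q)\le8\Lambda_0m .
\]
For $j=0,\dots,J-1$ we find $q_j\in Q$ with $F_j(q_j)\ge F_j^*-2m$, and we set $U_{j+1}:=\{c\in U_j:u_c(q_j)<32J\}$.

To find $q_j$, call the oracle with $\eta=1/(8\Lambda_0+3)$ on the system
\[
u(q)\ge0,\qquad v\le u(q),\qquad v\le2^j\mathbf 1,\qquad \tfrac1m\textstyle\sum_{c\in U_j}v_c\ge\gamma
\]
for each integer $\gamma\in[0,8\Lambda_0]$. A solution has $F_j(q)\ge(\gamma-3\eta)m$. Since $F_j$ is concave and $F_j(0)\ge0$, the point $q/(1+\eta)\in Q$ has value at least $(\gamma-1)m$. No certificate exists for $\gamma=\lfloor F_j^*/m\rfloor$, so the best point found serves as $q_j$.

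Let $q$ attain $F^*_{j+1}$, and evaluate $F_j$ at $(q+q_j)/2\in Q$. A constraint in $U_{j+1}$ contributes at least $\frac12\min\{u_c(q),2^{j+1}\}$. A constraint in $U_j\setminus U_{j+1}$ contributes at least $\frac12\min\{u_c(q_j),2^j\}$. The constraints in $U_{j+1}$ account for at most $64Jm$ of $F_j(q_j)$. Therefore
\[
F_j^*\ge\tfrac12F^*_{j+1}+\tfrac12\big(F_j^*-2m-64Jm\big).
\]
So $F^*_{j+1}\le F^*_j+(64J+2)m$. As $F_0^*\le2m$, we get $F_J^*\le68J^2m$. The cap in $F_J$ is inactive, because $u_c\le4/\delta\le2^J$ on $Q$.

Output $x+s\circ\bar q$, where $\bar q:=\frac1{2J}\sum_{j<J}q_j$. The ratio $u_c(\bar q)=\frac12+\frac1{2J}\sum_{j<J}u_c(q_j)$ is always at least $\frac12$, and it is at least $16$ for $c\notin U_J$. So every $q\in Q$ satisfies
\[
\sum_c\frac{u_c(q)}{u_c(\bar q)}\le2F_J^*+\frac{8\Lambda_0m}{16}\le\Lambda_0m. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
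\emph{Finding $x$.} We maintain a point $x$ that is $(\Lambda_0,\delta/8)$-central at a level $t\le t^*+2\delta$. Initially $(x,t,\delta)=(x^0,2,1)$, and this point is even $(4,1)$-central. In each step we call the oracle with $\eta=1/6$ on the system
\[
u_c(q)\ge\delta/\slk_c^t(x)\qquad\text{for all }c.
\]

Suppose that it returns a solution $q$. Then $x'':=x+\frac34s\circ q$ satisfies
\[
\slk_c^{t-\delta/2}(x'')\ge\tfrac34\big(\delta-\tfrac16\slk^t_c(x)\big)+\tfrac14\slk_c^t(x)-\tfrac\delta2=\tfrac\delta4+\tfrac18\slk^t_c(x).
\]
So $x''$ is $(8\Lambda_0,\delta/4)$-central at level $t-\delta/2$. We recenter it by Lemma~\ref{lem:center} and move to that level. This happens at most four times for each value of $\delta$.

Suppose instead that it returns a certificate $Y$. Let $\pi_c$ be proportional to $Y_c/\slk_c^t(x)$, with $\norm\pi_1=1$. The certificate says that
\begin{equation}\label{eq:pi}
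\ell_\pi(q):=\sum_c\pi_c\,\slk^t_c(x+s\circ q)<\delta\qquad\text{for all }q\in Q.
\end{equation}
In particular $P_{t-\delta}$ is empty, so $t<t^*+\delta$. If $\delta>\eps$ we halve $\delta$ and continue. Otherwise we stop and keep $x,t,\delta,\pi$.

\emph{Finding $y$.} We add to $\pi$ until $\ell_\pi$ is nearly constant on $\cL_s$, in the spirit of Sherman's repeated routing of residuals~\cite{She13}. We maintain $\pi\ge0$ with $\norm\pi_1\ge1$, a vector $g$ and a number $\kappa$ such that
\[
\ell_\pi(q)=\ell_\pi(0)+\inner{g,q}\text{ on }\cL_s,\quad
\inner{g,q}\le\kappa\text{ on }Q,\quad
\norm g_1\le3\kappa,\quad
\ell_\pi(0)\le7\delta-6\kappa .
\]
By~\eqref{eq:pi} this holds initially with $\kappa=\delta$ and $g=\nabla\ell_\pi$, since $\norm{\nabla\ell_\pi}_1\le\ell_\pi(0)<\delta$.

To halve $\kappa$, call the oracle with $\eta=1/4$ on the system $u(q)\ge0$, $\inner{g,q}/(3\kappa)\ge1$. A solution would give $\frac45q\in Q$ with $\inner{g,\frac45q}\ge\frac95\kappa$, which is impossible. So we obtain non-negative multipliers with
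\[
Y_0\Big(1-\frac{\inner{g,q}}{3\kappa}\Big)-\sum_cY_cu_c(q)>0\qquad\text{for all }q\in6Q.
\]
Taking $q=0$ gives $Y_0>\sum_cY_c$. Scale so that $Y_0=3\kappa$, and let $\tilde g:=g+\sum_cY_c\nabla u_c$. Then $\norm{\tilde g}_1\le6\kappa$. Also $\inner{\tilde g,q}\le3\kappa$ on $6Q$, so $\inner{\tilde g,q}\le\kappa/2$ on $Q$. In particular $\mu(\tilde g)\le\kappa/2$, and (T3) yields $g'\in\tilde g+\cL_s^\perp$ with $\norm{g'}_1\le3\kappa/2$. Add $Y_c/\slk^t_c(x)$ to each $\pi_c$. This raises $\ell_\pi(0)$ by at most $3\kappa$, so the invariant now holds with $g'$ and $\kappa/2$.

Stop when $\kappa\le\delta^2$, and set $y_e:=\pi_{e,+}-\pi_{e,-}+g_e/s_e$. The first part of the invariant says exactly that $y\in\cL^\perp$. Since $s_e\ge\delta/16$, we have $\sum_e|g_e|/s_e\le48\delta$. Thus
\[
\norm y_1\le\norm\pi_1+48\delta,\qquad
\inner{y,x}\ge t\norm\pi_1-\ell_\pi(0)-96\delta\ge t\norm\pi_1-103\delta .
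\]
The claim follows because $\norm\pi_1\ge1$, $\delta\le\eps$ and $t\ge\norm x_\infty\ge\frac12$. We made $\tO(1)$ oracle calls in total.
\end{proof}

\subsection{Solving Maximum Flow with Testers}\label{sec:flow}

\begin{lemma}\label{lem:flowtester}
A cheap procedure builds an $\tO(1)$-tester for $\cL=\{Wf:Bf=0\}$.
\end{lemma}
\begin{proof}
Take the tree of Fact~\ref{fact:tree} and set $(Kq)_\nu:=(BW^{-1}q)(S_\nu)/\cp(\nu)$. There are no auxiliary variables. Rows have $\ell_1$ norm $1$ and columns have $O(\log n)$ non-zero entries, which gives (T1). For (T2), route the demand $BW^{-1}q$ by a flow $f$ from Fact~\ref{fact:two}, and return $q-Wf$. Here $\norm{Wf}_\infty\le2\alpha_0\norm{Kq}_\infty$.

For (T3), let $\norm q_\infty\le1$. Some $q'\in\cL$ lies within $\ell_\infty$ distance $r=\alpha_0\norm{Kq}_\infty$ of $q$. Hence
\[
\inner{g,q}\le(1+r)\mu(g)+r\norm g_1\le\mu(g)+2\alpha_0\norm g_1\norm{Kq}_\infty .
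\]
Apply Fact~\ref{fact:box} with $\gamma=2\alpha_0\norm g_1$ and $\zeta=\norm g_1/12$, and return $g-K^\top\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $\cX=\{Wf:Bf=d\}$, and take $x^0$ from Fact~\ref{fact:two}. The space $\cL_s$ is the space of Lemma~\ref{lem:flowtester} for the weights $2w_e/s_e$, which are polynomially bounded integers. So Proposition~\ref{prop:reg} applies. It returns $x=Wf$ with $Bf=d$, and $y=W^{-1}B^\top\phi$ for some $\phi$. We recover $\phi$ by summing along a spanning tree. Since $\inner{d,\phi}=\inner{y,x}$, the feasible solutions $f$ and $\phi/\norm y_1$ have values within a factor $1+O(\eps)$.
\end{proof}

\section{A Work-Efficient Parallel Solver for Sparse Inequalities}\label{sec:solver}

We now prove Theorem~\ref{thm:solver}. Notation in this section is local to it. The core is the bounded-degree case.

\begin{proposition}\label{prop:core}
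Let $A$ have entries in $[-1,1]$, at most $N\ge2$ rows and columns, and between one and six non-zero entries in each row and column. Let $1\le R\le N$ and $Z:=\{z:\norm z_\infty\le R,\ \norm z_1\le N\}$. With $N\log^{O(1)}N$ work and $R\log^{O(1)}N$ depth we can deterministically find either $x$ with $Ax\le b+O(\log N)\mathbf 1$, or $Y\ge0$ with $\inner{Y,Az-b}>0$ for all $z\in Z$.
\end{proposition}

The point $x$ will move for one unit of time with a velocity $z$ that is updated only occasionally. Velocity updates are paid for by descent steps, as in linear coupling~\cite{AO17}. Coordinates are updated at adaptive, non-uniform rates, as in~\cite{Wic26}. To keep every rate below $O(R)$, we add the coupling term of Sherman's area-convex regularizer~\cite{She17b}.

\textbf{Roadmap.} Section~\ref{sec:alg} states the algorithm and Section~\ref{sec:correct} proves it correct. Section~\ref{sec:impl} bounds its work and depth, and removes the degree restriction.

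\subsection{The Algorithm}\label{sec:alg}

We may assume that
\begin{equation}\label{eq:b}
\norm b_\infty\le6R\qquad\text{and}\qquad\textstyle\sum_j\max\{-b_j,0\}\le6N .
\end{equation}
Indeed, a row with $b_j<-6R$ is a certificate by itself. If the second condition fails, the indicator of the rows with $b_j<0$ is a certificate. If $b_j>6R$, lower it to $6R$. That row still holds on all of $Z$, so it can be dropped from any certificate.

Let $\sigma>0$ be a sufficiently small absolute constant. In Lemmas~\ref{lem:pot}--\ref{lem:count}, constants hidden in $O(\cdot)$ do not depend on $\sigma$. Set $T:=\lceil R/\sigma^2\rceil$, $\tau:=1/T$ and $H:=CN\ln N$, for a sufficiently large absolute constant $C$.

Let $\rho$ be the even, continuously differentiable, piecewise quadratic function with $\rho(0)=0$ and $\rho''(\zeta)=2^{-\lfloor\log_2(1+|\zeta|)\rfloor}$. Then $\rho''(\zeta)\ge1/(1+|\zeta|)$ and $0\le\rho(\zeta)\le2|\zeta|\ln(1+|\zeta|)$.

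The state consists of $x$, $z$, $Y$ and a time $t$. Write $i\sim j$ if $A_{ji}\ne0$. The following quantities are functions of the current state:
\begin{gather*}
\omega:=Ax-tb,\qquad y_j:=e^{\omega_j},\qquad k_i:=1+\sum_{j\sim i}y_j,\qquad\theta:=-A^\top Y,\\
\hat y_j:=y_j\Big(1+\sigma\sum_{i\sim j}\big(1-z_i^2/R^2\big)\Big),\qquad
\psi_i(\zeta):=\theta_i\zeta-\rho(\zeta)+\sigma k_i\big(1-\zeta^2/R^2\big).
\end{gather*}
Each variable divides the rounds into its own \emph{epochs}. To start an epoch, variable $i$ sets
\[
\bar k_i\gets k_i,\qquad\lambda_i\gets|z_i|+\bar k_i,\qquad r_i\gets\lceil R/\lambda_i\rceil,\qquad\Gamma_i\gets1/N .
\]

\begin{algorithm}[h]
\caption{Solver for bounded-degree systems}\label{alg}
\begin{algorithmic}[1]
\State Set $x,z,Y,t$ to zero, and start an epoch for every $i$.
\For{$T$ rounds}
\State $x\gets x+\tau z$ and $t\gets t+\tau$; then $g\gets A^\top\hat y$ and $Y\gets Y+\tau\hat y$. \Comment{Drift}
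\ForAll{$i$ with $|g_i|>2\Gamma_i$, simultaneously}
\State $x_i\gets x_i-\sigma g_i/k_i$ and $\Gamma_i\gets|g_i|$. \Comment{Relax}
\EndFor
\ForAll{$i$ whose epoch has lasted $r_i$ rounds or that have $k_i\notin[\bar k_i/2,2\bar k_i]$}
\State $z_i\gets\arg\max_{|\zeta|\le R}\psi_i(\zeta)$, and start a new epoch. \Comment{Refresh}
\EndFor
\If{$\sum_i\lambda_i>H$} \Return the certificate $Y$. \EndIf
\EndFor
\State \Return the solution $x$.
\end{algorithmic}
\end{algorithm}

We always have $y_j\le\hat y_j\le2y_j$, and so $|g_i|\le2k_i$ when $g$ is computed. A drift changes $\omega_j$ by at most $12\sigma^2$, and a relaxation step changes it by at most $12\sigma$. Hence throughout an epoch of $i$,
\begin{equation}\label{eq:stable}
\bar k_i/4\le k_i\le4\bar k_i\qquad\text{and}\qquad|g_i|\le8\bar k_i .
\end{equation}

\subsection{Correctness}\label{sec:correct}

We use the potential
\[
\Psi:=\inner{b,Y}+\norm y_1+\sum_i\psi_i(z_i)
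=\inner{Y,b-Az}+\norm{\hat y}_1+\sum_i\Big(\sigma\big(1-z_i^2/R^2\big)-\rho(z_i)\Big).
\]
Let $F_i$ be the change in $\psi_i'(z_i)$ since the current epoch of $i$ began. In terms of the changes in $\theta_i$ and $k_i$,
\[
F_i=\Delta\theta_i-2\sigma z_i\,\Delta k_i/R^2 .
\]
When the epoch began, $z_i$ maximized $\psi_i$ on $[-R,R]$. So for $|\zeta|\le R$ and $h:=\zeta-z_i$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\psi_i(\zeta)-\psi_i(z_i)\le F_ih-\frac{h^2}{2(1+\max\{|z_i|,|\zeta|\})}-\frac{\sigma k_ih^2}{R^2}.
\end{equation}

Call the epoch \emph{heavy} if $\bar k_i\ge R$, and \emph{light} otherwise. A heavy epoch has $r_i=1$. A light epoch has $\lambda_i\le2R$, and so $r_i\le3R/\lambda_i$. Each round changes $\theta_i$ by $-\tau g_i$. By~\eqref{eq:stable}, throughout a light epoch
\begin{equation}\label{eq:force}
|F_i|\le8r_i\tau\bar k_i+8\sigma\bar k_i/R\le24\sigma^2+8\sigma\le1/8 .
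\end{equation}

\begin{lemma}\label{lem:pot}
$\Psi\le O(N)$ at the end of every round.
\end{lemma}
\begin{proof}
Initially $\Psi=O(N)$. If a drift or relaxation step changes $\omega_j$ by $\Delta_j$, call $y_j\Delta_j^2$ the \emph{movement} of row $j$ in that step. Here $y_j$ is the value before the step.

\emph{Drift.} Here $\Delta=\tau(Az-b)$. Let $\hat y'$ be the new value of $\hat y$. By the second formula for $\Psi$, the potential changes by
\[
-\sum_j\hat y_j'\big(e^{-\Delta_j}-1+\Delta_j\big)\le-\tfrac14\sum_jy_j\Delta_j^2 .
\]

\emph{Relaxation.} Let $\xi$ be the change in $x$, so that $\Delta=A\xi$. Let $S$ be the sum of $g_i^2/k_i$ over the relaxed variables. By Cauchy--Schwarz, $\sum_jy_j\Delta_j^2\le6\sum_ik_i\xi_i^2=6\sigma^2S$. The potential changes by
\[
\sum_j\hat y_j(e^{\Delta_j}-1)\le\inner{g,\xi}+2\sum_jy_j\Delta_j^2\le-\tfrac\sigma2S-\sum_jy_j\Delta_j^2 .
\]

\emph{Refresh.} A refresh changes none of $y,k,\theta$, so we can treat each variable $i$ separately. We drop its index. Let $\Gamma$ be the final threshold of the ending epoch. Let $M$ be the total movement of the rows $j\sim i$ during that epoch. In each of its rounds $|g|\le2\Gamma$, so $|\Delta\theta|\le2r\tau\Gamma$. By Cauchy--Schwarz over its at most $2r$ steps, $(\Delta k)^2=O(r\bar kM)$. Hence
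\[
F^2=O\big(r^2\tau^2\Gamma^2+\sigma^2r\bar kM/R^2\big).
\]
If the epoch is heavy, then $r=1$. The last term of~\eqref{eq:taylor} bounds the increase in $\Psi$ by
\[
F^2R^2/(4\sigma k)=O(\sigma^3\Gamma^2/\bar k+\sigma M).
\]
If the epoch is light, we use the middle term. By~\eqref{eq:force}, the right side of~\eqref{eq:taylor} is negative when $|h|\ge1+|z|$. Otherwise it is at most $Fh-h^2/(4(1+|z|))$. So the increase is at most
\[
(1+|z|)F^2\le\lambda F^2=O(\sigma^4\Gamma^2/\lambda+\sigma^2\bar kM/R)=O(\sigma^3\Gamma^2/\bar k+\sigma M).
\]

It remains to pay for these increases. Each movement is counted by at most six epochs. So for small $\sigma$, the terms $O(\sigma M)$ are covered by the decreases due to movement. If the epoch contains a relaxation of $i$, the last one contributed at least $\sigma\Gamma^2/(8\bar k)$ to $\frac\sigma2S$. This covers the term $O(\sigma^3\Gamma^2/\bar k)$. If it contains none, then $\Gamma=1/N$. There are at most $NT\le2N^2/\sigma^2$ refreshes, so these remaining terms sum to $O(1)$.
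\end{proof}

\begin{lemma}\label{lem:output}
The output of Algorithm~\ref{alg} is as required by Proposition~\ref{prop:core}.
\end{lemma}
\begin{proof}
If it returns $x$, then $t=1$ and $y_j\le k_i\le2H$ for $i\sim j$. So $Ax-b\le\ln(2H)\mathbf 1$.

Suppose that it returns $Y$, and let $z^*\in Z$. Every current epoch is light or has just begun, so $|F_i|\le1/8$ for all $i$. Apply~\eqref{eq:taylor} with $\zeta=z_i^*$. Its right side is at most $-|h|/8$ if $|h|\ge1+|z_i^*|$, and at most $|h|/8$ otherwise. In both cases
\[
\psi_i(z^*_i)\le\psi_i(z_i)-|z_i|/8+1+|z_i^*| .
\]
On the other hand, $\sum_i\psi_i(z_i^*)\ge-\inner{Y,Az^*}-2N\ln(1+R)$. Combining these with Lemma~\ref{lem:pot} gives
\[
\inner{Y,Az^*-b}\ge\norm y_1+\norm z_1/8-O(N\ln N).
\]
Finally, $H<\sum_i\lambda_i\le\norm z_1+2N+12\norm y_1$. So the right side is positive if $C$ is large enough.
\end{proof}

\subsection{Parallel Implementation}\label{sec:impl}

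\begin{lemma}\label{lem:count}
There are $O(H/\sigma^2)$ epochs in total. Each contains $O(\log N)$ relaxations of its variable.
\end{lemma}
\begin{proof}
Every round starts with $\sum_i\lambda_i\le H$. Within an epoch, each relaxation more than doubles $\Gamma_i$, which stays in $[1/N,8\bar k_i]$. This proves the second claim. By~\eqref{eq:stable} and a geometric sum, it also shows that the relaxations of one epoch move $x_i$ by $O(\sigma)$ in total.

Let $\mathcal E$ be the number of epochs. At most $N$ are unfinished. Charge an epoch that lasts its full $r_i$ rounds to those rounds, at the rate $1/r_i\le\lambda_i/R$ per round. This shows that there are at most $TH/R=O(H/\sigma^2)$ such epochs.

In every other epoch, $\ln k_i$ changes by at least $\ln2$. Now $\ln k_i$ is non-negative and starts at $O(1)$, so its total variation is at most $O(1)$ plus twice the sum of its increases. In one step it increases by at most $\sum_{j\sim i}\max\{\Delta_j,0\}$. Summed over all $i$ and all drifts, this is $O(H)$, by~\eqref{eq:b} and $\norm z_1\le H$. Summed over all $i$ and all relaxation steps, it is $O(\sigma\mathcal E)$. Thus $\mathcal E\le O(H/\sigma^2)+O(\sigma\mathcal E)$, and the claim follows for small $\sigma$.
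\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Call a relaxation or a refresh of one variable an \emph{event}. By Lemma~\ref{lem:count} there are $O(N\log^2N)$ events. There are $T=O(R)$ rounds, and $R\le N$. So it suffices to spend polylogarithmic depth per round, and polylogarithmic work per event and per round.

Drifts are performed implicitly. Between events of $i$, the value $x_i$ is linear in the round number. Between events of the variables $i\sim j$, the values $y_j$ and $\hat y_j$ form geometric sequences, and $Y_j$ grows by a geometric sum. We store each of these as of its last event. Then any one of them, and hence any $k_i$, $g_i$ or $\theta_i$, can be evaluated with $O(1)$ operations. A refresh maximizes a concave function with $O(\log N)$ quadratic pieces.

Each variable stores a wake-up round. This is the round of its next event, assuming that no variable sharing a row with it has an event in the meantime. To compute it, we need the first round in which $g_i$ or $k_i$ crosses a given threshold. That is, we need the sign pattern on $\{0,\dots,T\}$ of a sequence $p\mapsto\sum_lc_l\mu_l^p$ with at most seven terms and all $\mu_l>0$. Divide by $\mu_1^p$ and take first differences, which removes one term. By induction, the differences have constant sign on each of $O(1)$ computable intervals. On each interval the quotient is monotone, so binary search applies. This takes $O(\log N)$ operations.

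Keep a balanced binary tree over the variables. Each node stores the earliest wake-up round and the sum of the $\lambda_i$ below it. In each round, extract the variables that are due and perform their relaxations. Then test the refresh condition for them and for all variables that share a row with a relaxed variable. Finally, update the rows of the variables that had an event, recompute the wake-up rounds of all variables in those rows, and update the tree. Each event affects $O(1)$ rows and variables, which gives the required bounds. Correctness is Lemma~\ref{lem:output}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solver}]
A zero row is either always satisfied or a certificate, and zero columns can be ignored. After removing them, $\norm z_\infty\le\load_A(z)$, so we may assume $R\le N$.

For each variable $z_i$, build a balanced binary tree of copies with root $z_i$ and one leaf for each non-zero entry in column $i$. Require each copy to equal its parent. For each row $j$, build a balanced binary tree on the leaves that belong to its entries. The leaf for $A_{ji}$ has weight $|A_{ji}|$ and is taken with the sign of $A_{ji}$. Each internal node gets a new variable, which is required to equal the average of its children, weighted by their total leaf weights. Replace row $j$ by the inequality $\norm{A_j}_1\cdot(\text{root})\le b_j$, and write each equation as two inequalities.

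The new system has size $O(N)$ and degrees at most six. Every $z$ with $\norm z_\infty\le R$ and $\load_A(z)\le N$ has an extension that satisfies all the equations, with $\ell_\infty$ norm at most $R$ and $\ell_1$ norm $O(N\log N)$. So a certificate for the new system restricts to one for the old. Conversely, if every new inequality is violated by at most $\eta'$, then every old one is violated by $O(\eta'\log N)$. This is because errors only add up along the depth of a tree of copies or averages.

Now multiply $b$ and both norm bounds by $\eta^{-1}\log^{O(1)}(N/\eta)$, apply Proposition~\ref{prop:core}, and scale back.
\end{proof}

\section{Work-Efficient Parallel Transshipment}\label{sec:ts}

To prove Theorem~\ref{thm:ts}, we need a tester for
\[
\cL:=\{W^{-1}B^\top\phi:\inner{d,\phi}=0\}.
\]

\textbf{Why the known approximators do not suffice.} The cost approximators of~\cite{RGH22,GKZ25} express a potential through low-diameter clusters. The coefficients are bounded in terms of $\norm q_\infty$, but one large $q_e$ can make many of them large. The cut coordinates of~\cite{Wic26} have the opposite defect. Their total size is bounded in terms of $\norm q_1$, but on a path a single coefficient can be of order $n\norm q_\infty$.

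\textbf{Combining them.} We give each low-diameter cluster its own copy of the cut coordinates. A copy only has to describe the potential inside its cluster, so its entries can be kept small. All copies use the same tree, so their consistency can be checked at low load.

\subsection{Preliminary: Neighborhood Covers and Oblivious Routing}

\begin{fact}[\cite{RGH22}; see Section 3 of~\cite{GKZ25}]\label{fact:cover}
The following are cheap to compute.
\begin{enumerate}
\item For any $r\ge1$, a collection of $O(\log n)$ families of disjoint clusters $C\subseteq V$ such that every ball of radius $r$ lies in some cluster and every $G[C]$ has diameter $\tO(r)$.
\item Products with $\mathsf M$ and $\mathsf M^\top$, for a matrix $\mathsf M$ with $B\mathsf Md'=d'$ and $\norm{W\mathsf Md'}_1\le\tO(1)\cdot\OPT(d')$ for all demands $d'$. Here $\OPT$ is the transshipment optimum.
\end{enumerate}
\end{fact}

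The covers are stated there for radii that grow by a polylogarithmic factor. Rounding $r$ up, and using the single cluster $V$ once $r$ exceeds the diameter, gives the form above.

Fix a sufficiently large integer $\beta=\tO(1)$. The \emph{scales} are $i=0,1,\dots$, up to the first $i$ with $\beta^i>n\max_ew_e$. At scale $i$, take a cover for radius $2\beta^i$ whose clusters have diameter at most $D_i:=\beta^{i+1}$. Clusters from different families or scales are treated as distinct. Call $(C,C')$ a \emph{nested pair of scale $i$} if $C\subseteq C'$, where $C$ has scale $i-1$ and $C'$ has scale $i$. A cluster is the first member of $O(\log n)$ nested pairs.

\subsection{A Tester for Potentials}

Let $\cT$ be the tree of Fact~\ref{fact:tree}. A non-root node $\nu$ \emph{splits} a cluster $C$ if $C$ meets both $S_\nu$ and $V\setminus S_\nu$. Let $f_0,\phi_0$ be the transshipment solutions for $d$ given by Fact~\ref{fact:two}.

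\textbf{Variables.} For each cluster $C$ and each $\nu$ that splits it, there is a variable $a_{C,\nu}$. If $C$ has scale $i$ and $u,v\in C$, put
\[
\Delta_C(u,v):=D_i\sum_{\nu\text{ splits }C}a_{C,\nu}\big(1_{S_\nu}(u)-1_{S_\nu}(v)\big).
\]
This is the estimate of $\phi(u)-\phi(v)$ held by $C$. It has $O(\log n)$ non-zero terms, and it satisfies $\Delta_C(u,v)+\Delta_C(v,v')=\Delta_C(u,v')$ identically.

For each nested pair $(C,C')$ there is a variable $p_{C,C',\nu}$ for each non-leaf node $\nu$ that splits $C$ or has a child that does. For leaves $\nu$ we set $p_{C,C',\nu}:=0$.

\textbf{Equations.} There are three kinds:
\begin{align}
a_{C',\nu}-a_{C,\nu}/\beta&=p_{C,C',\nu}-p_{C,C',\nu^+},\label{eq:nest}\\
\Delta_C(u,v)/D_i&=w_eq_e/D_i,\label{eq:edge}\\
\inner{Wf_0,q}/\norm{Wf_0}_1&=0.\label{eq:obj}
\end{align}
We impose~\eqref{eq:nest} for every nested pair $(C,C')$ and every $\nu$ that splits $C$. We impose~\eqref{eq:edge} for every edge $e=(u,v)$, every scale $i$ with $D_i\ge w_e$, and every cluster $C$ of that scale that contains $u$ and $v$.

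Each equation has coefficients of total absolute value $O(\log n)$. Dividing by this bound gives the matrix $K$. A cluster $C$ is split by $O(|C|\log n)$ nodes, so $K$ has $\tO(m)$ non-zero entries. To build it, list for each vertex its ancestors and its clusters. Sorting and counting then determines which nodes split which clusters and which pairs are nested. This is cheap.

\begin{lemma}\label{lem:T1}
$K$ satisfies (T1) with $\alpha=\tO(1)$.
\end{lemma}
\begin{proof}
Let $q=W^{-1}B^\top\phi\in\cL$. We first extend $\phi$ to all nodes of $\cT$ so that the differences $h_\nu:=|\phi(\nu)-\phi(\nu^+)|$ satisfy
\begin{equation}\label{eq:ext}
\sum_\nu\cp(\nu)\,h_\nu\le\alpha_0\norm q_1 .
\end{equation}
This step is the duality argument of~\cite[Lemma 3.2]{Wic26}. By linear programming duality, the minimum of the left side equals the maximum of $\inner{d',\phi}$ over demands $d'$ with $|d'(S_\nu)|\le\cp(\nu)$ for all $\nu$. Such a demand is routed by a flow $f$ with $\norm{Wf}_\infty\le\alpha_0$. So $\inner{d',\phi}=\inner{Wf,q}\le\alpha_0\norm q_1$.

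For each cluster $C$, let $\phi_C$ be the extended potential clipped to the interval $[\min_C\phi,\max_C\phi]$. It agrees with $\phi$ on $C$. For clusters and nested pairs of scale $i$, set
\[
a_{C,\nu}:=\frac{\phi_C(\nu)-\phi_C(\nu^+)}{D_i},\qquad
p_{C,C',\nu}:=\frac{\phi_{C'}(\nu)-\phi_C(\nu)}{D_i}.
\]
The second expression vanishes on the leaves in $C$, so~\eqref{eq:nest} holds. Telescoping gives $\Delta_C(u,v)=\phi(u)-\phi(v)$, so~\eqref{eq:edge} holds. Also $\inner{Wf_0,q}=\inner{d,\phi}=0$, which is~\eqref{eq:obj}. The values of $\phi$ on a cluster of scale $i$ span an interval of length at most $D_i\norm q_\infty$. So all auxiliary variables have absolute value at most $\norm q_\infty$.

It remains to bound the load. Clipping does not increase differences, so $|a_{C,\nu}|\le h_\nu/D_i$ at scale $i$. Equation~\eqref{eq:obj} has load at most $\norm q_1$. An edge $e$ has $O(\log^2n)$ equations~\eqref{eq:edge}. Each has load at most $|q_e|+\sum_\nu h_\nu/w_e$, where $\nu$ ranges over the nodes whose cut contains $e$. By~\eqref{eq:ext}, these loads sum to $\tO(\norm q_1)$.

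Now fix a nested pair $(C,C')$ of scale $i$, and write $p_\nu$ for $p_{C,C',\nu}$. If $\nu$ splits $C$, then $|p_\nu-p_{\nu^+}|\le2h_\nu/D_i$. There is a path from $\nu$ down to a leaf in $C$. All its nodes split $C$, and $p$ vanishes at its end. So both $|p_\nu|$ and $|p_{\nu^+}|$ are at most $2\sum h_{\nu'}/D_i$, summed over the nodes $\nu'$ of this path. A node $\nu'$ lies only on the paths that start at itself or at one of its $O(\log n)$ ancestors. Hence the equations~\eqref{eq:nest} of this pair have total load
\[
O(\log n)\sum_{\nu\text{ splits }C}h_\nu/D_{i-1}.
\]
If $\nu$ splits $C$, then $G[C]$ has an edge of weight at most $D_{i-1}$ with exactly one endpoint in $S_\nu$. So $\nu$ splits at most $D_{i-1}\cp(\nu)$ clusters in any one disjoint family of scale $i-1$. Summing over families, scales and nested pairs gives a load of $O(\log^4n)\sum_\nu\cp(\nu)h_\nu$. By~\eqref{eq:ext} this is $\tO(\norm q_1)$.
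\end{proof}

\begin{lemma}\label{lem:T2}
$K$ satisfies (T2) with $\alpha=\tO(1)$.
\end{lemma}
\begin{proof}
Suppose that each of the equations~\eqref{eq:nest}--\eqref{eq:obj} is violated by at most $\eta$. Take a nested pair of scale $i$ and vertices $u,v\in C$. Sum~\eqref{eq:nest} with signs along the tree path from $u$ to $v$. The $p$ terms cancel, and we get
\begin{equation}\label{eq:agree}
|\Delta_{C'}(u,v)-\Delta_C(u,v)|\le O(\log n)\,D_i\,\eta .
\end{equation}

We claim that on every simple cycle, of length $L$ say, the sum of $\pm w_eq_e$ has absolute value at most $\zeta L$, where $\zeta=\tO(\eta)$. Here the signs follow the direction of traversal.

Write the cycle as a walk that starts and ends at the same vertex, and place its vertices at their distances along the walk in $[0,L]$. A \emph{piece of scale $i$} is a non-empty subwalk formed by the vertices in an interval $[l\beta^i,(l+1)\beta^i)$ with $l$ an integer. Assign to each piece a cluster of scale $i$ that contains the ball of radius $2\beta^i$ around its first vertex. Let $\Sigma_i$ be the sum of $\Delta_C(\text{first vertex},\text{last vertex})$ over the pieces of scale $i$ and their clusters $C$, plus the sum of $\pm w_eq_e$ over the edges between consecutive pieces.

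Pieces of scale $0$ are single vertices, so $\Sigma_0$ is the sum we want to bound. Let $I$ be the least scale with $\beta^I>L$. It has one piece, which is closed, so $\Sigma_I=0$.

Now let $1\le i\le I$. A piece of scale $i$, with cluster $C'$, consists of pieces of scale $i-1$ joined by edges of weight less than $\beta^i$. The cluster $C$ of each smaller piece has diameter at most $\beta^i$. It contains a vertex within distance $\beta^i$ of the first vertex of the larger piece. So $(C,C')$ is a nested pair. Split $\Delta_{C'}$ by additivity, and apply~\eqref{eq:agree} to each smaller piece and~\eqref{eq:edge} to each joining edge. There are at most $2L/\beta^{i-1}$ pieces of scale $i-1$. Hence $|\Sigma_i-\Sigma_{i-1}|\le O(\beta^2\log n)\,\eta L$. Summing over $i$ proves the claim.

By the claim, the difference constraints $|\phi(u)-\phi(v)-w_eq_e|\le\zeta w_e$, for $e=(u,v)$, have no negative cycle. So $q$ is within $\ell_\infty$ distance $\zeta$ of the image of $W^{-1}B^\top$.

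To find a nearby point of this image, let $\Pi:=W^{-1}B^\top\mathsf M^\top W$. Since $B\mathsf MB=B$, the map $\Pi$ fixes the image pointwise. Also $\norm\Pi_{\infty\to\infty}=\norm{W\mathsf MBW^{-1}}_{1\to1}=\tO(1)$. So $\phi:=\mathsf M^\top Wq$ satisfies
\[
\norm{W^{-1}B^\top\phi-q}_\infty=\norm{\Pi q-q}_\infty=\tO(\eta).
\]
By~\eqref{eq:obj}, $|\inner{d,\phi}|=|\inner{Wf_0,\Pi q}|\le\tO(\eta)\norm{Wf_0}_1\le\tO(\eta)\inner{d,\phi_0}$. Return
\[
q':=W^{-1}B^\top\Big(\phi-\frac{\inner{d,\phi}}{\inner{d,\phi_0}}\,\phi_0\Big)\in\cL .
\]
Since $\norm{W^{-1}B^\top\phi_0}_\infty\le1$, we have $\norm{q'-q}_\infty=\tO(\eta)$.
\end{proof}

\begin{lemma}\label{lem:T3}
(T3) holds for $\cL$.
\end{lemma}
\begin{proof}
We have $\cL^\perp=\{Wf:Bf\in\R d\}$. So $\mu(g)=\min_\lambda\OPT(BW^{-1}g+\lambda d)$. By the triangle inequality, the best $\lambda$ satisfies $|\lambda|\,\OPT(d)\le2\norm g_1$, and hence $|\lambda|\le4\norm g_1/\norm{Wf_0}_1$. Try the $O(1)$ multiples of $\norm g_1/(24\norm{Wf_0}_1)$ in this range. For one of them the optimum is at most $\mu(g)+\norm g_1/24$. Solve each instance by Fact~\ref{fact:two}, and return $Wf$ for the cheapest flow $f$ found.
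\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:ts}]
Let $\cX=\{W^{-1}B^\top\phi:\inner{d,\phi}=1\}$. Its minimum $\ell_\infty$ norm is $1/\OPT(d)$, so $x^0:=W^{-1}B^\top\phi_0/\inner{d,\phi_0}$ is within a factor $2$ of optimal. The space $\cL_s$ is the space $\cL$ for the weights $s_ew_e$. Multiplying these by a common power of two makes them polynomially bounded integers and does not change the space. So Lemmas~\ref{lem:T1}--\ref{lem:T3} provide the testers that Proposition~\ref{prop:reg} requires.

With $\tO(m)$ work and $\tO(1/\eps)$ depth, the proposition returns $x=W^{-1}B^\top\phi$ with $\inner{d,\phi}=1$, and $y=Wf$ with $Bf=\lambda d$, where $\lambda=\inner{y,x}>0$. We recover $\phi$ by summing along a spanning tree. The potential $\phi/\norm x_\infty$ is dual feasible and has value $1/\norm x_\infty$. The flow $f/\lambda$ routes $d$ at cost
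\[
\frac{\norm y_1}{\inner{y,x}}\le\frac{1+O(\eps)}{\norm x_\infty}.
\]
By weak duality both are $(1+O(\eps))$-approximate. Dividing $\eps$ by a constant completes the proof.
\end{proof}

\end{document}
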